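\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\Cox{\hfill\Box}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\CC{\mathcal C}
\def\PP{\mathcal P}
\def\TT{\mathcal T}
\def\KK{\mathcal K}
\def\gh{\mathfrak g}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Gibbs properties of transformed spin systems on general graphs:\\ the Ising model is the worst case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider spin systems with arbitrary finite spin spaces, external fields and pair interactions, on an arbitrary graph. We show that any two boundary conditions can be coupled so that the spins disagree only on the boundary cluster of the random-cluster representation of the zero-field Ising ferromagnet with the same interaction strength. Consequently, all systems of a given strength have a unique Gibbs measure, and stay Gibbsian under all single-site transformations, exactly when this Ising model has a unique Gibbs measure. The same threshold is exact for the transforms of the $q$-state Potts model, for every $q$. On $\Z^d$ the Gibbsian regime includes the Ising critical point, and strong spatial mixing holds at all higher temperatures.
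\end{abstract}

\section{Introduction}\label{sect:intro}

A Gibbs measure may lose the Gibbs property when its spins are merged, erased, or observed with noise \cite{vEFS,vEFdHR}. The fuzzy Potts model, in which some of the $q$ Potts states are identified, has served as a test case. Maes and Vande Velde \cite{MVV} suggested that on $\Z^d$ it might be Gibbsian just when the Potts model has a unique Gibbs measure. H\"aggstr\"om \cite{H3} disproved this, and H\"aggstr\"om and K\"ulske \cite{HK} showed that the suggestion is right on trees and wrong in mean field.

Behind these results lies a general question: down to which temperature is a spin system safe from such pathologies? Given the observed configuration, the hidden spins form a system with the original interaction and with inhomogeneous constraints and fields, which the observations may choose in the most unfavourable way. To prove Gibbsianness, one excludes a phase transition uniformly over these choices \cite{HaK,KO}. Symmetry and monotonicity are in general lost, and what remains are criteria such as Dobrushin's condition \cite{D} and disagreement percolation \cite{BM}. These are not sharp on lattices.

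We answer the question for pair interactions, on every graph. Define the {\it strength} of a pair interaction $\Phi$ as
\begin{equation}\label{eq:strength}
\|\Phi\|=\frac14\max_{a,a',b,b'}\big(\Phi(a,b)-\Phi(a,b')-\Phi(a',b)+\Phi(a',b')\big).
\end{equation}
It is at most $\max|\Phi|$, and it does not see external fields. The Ising interaction $\beta ab$ and the Potts interaction $2\beta I_{\{a=b\}}$ both have strength $\beta$. Given numbers $J=(J_e)_{e\in E}$ in $[0,\infty)$, we call a pair system on a graph $G=(V,E)$ {\it bounded by $J$} if its interaction on each edge $e$ has strength at most $J_e$. The spin spaces are arbitrary finite sets, and no assumption is made on the fields or on the signs of the interactions. Full definitions are in Sections \ref{sect:model} and \ref{sect:quasilocal}.

\begin{thm}\label{thm:gibbs}
Let $G$ be a countably infinite, locally finite graph with couplings $J$, and let $q\ge2$. The following are equivalent.
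\begin{description}
\item{\bf (i)} The zero-field Ising model with couplings $J$ has a unique Gibbs measure.
\item{\bf (ii)} Every pair system bounded by $J$ has a unique Gibbs measure.
\item{\bf (iii)} For every pair system bounded by $J$, every single-site transform of each of its Gibbs measures is Gibbsian.
\item{\bf (iv)} The $q$-state Potts model with couplings $J$ has a Gibbs measure all of whose single-site transforms are Gibbsian.
\end{description}
\end{thm}

So an equivalence between Gibbsianness and uniqueness does hold on all graphs, once all single-site transformations are admitted. The uniqueness that matters is that of the Ising model, whatever the value of $q$.

Theorem \ref{thm:gibbs} rests on a finite-volume comparison, which is our main result. It is known that the disagreements caused by a change of boundary condition can be confined to the clusters of an independent percolation process \cite{BM}. We identify the optimal percolation process for this purpose. We write $\osc f=\max f-\min f$.

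\begin{thm}\label{thm:coupling}
Let $G=(V,E)$ be finite, and consider a pair system bounded by $J$. Let $\pi^f$ and $\pi^{f'}$ be its Gibbs measures in two additional fields $f=(f_x)_{x\in V}$ and $f'=(f'_x)_{x\in V}$, and let $h\in[0,\infty)^V$ satisfy
\begin{equation}\label{eq:fields}
\osc(f_x-f'_x)\le 4h_x\qquad\mbox{for all }x\in V.
\end{equation}
Then there is a triple $(X,X',\CC)$ such that
\begin{description}
\item{\bf (a)} $X$ has law $\pi^f$ and $X'$ has law $\pi^{f'}$;
\item{\bf (b)} $\CC\subset V$ has the law of the cluster of the ghost vertex in the random-cluster representation of the Ising model with couplings $J$ and field $h$;
\item{\bf (c)} $X(x)=X'(x)$ for all $x\notin\CC$.
\end{description}
\end{thm}

In particular, $\P(X(x)\ne X'(x))$ is at most the Ising magnetization at $x$. When $f$ and $f'$ come from two boundary conditions, $\CC$ is the boundary cluster of the wired random-cluster model. The set $\CC$ cannot be made smaller: for the Ising model in the fields $h$ and $-h$, every coupling disagrees at $x$ with probability at least $\P(x\in\CC)$.

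The closest earlier result is the inequality of Ding, Song and Sun \cite{DSS}. For the ferromagnetic Ising model in the fields $g+h$ and $g-h$, with $h\ge0$, they proved that the difference between the two magnetizations at a vertex is largest when $g=0$. This is the one-vertex consequence of Theorem \ref{thm:coupling} for two-valued spins and ferromagnetic couplings. We borrow from them the plan of treating the $h_x$ one at a time and interpolating between $h_x=0$ and $h_x=\infty$. The new ingredient is Proposition \ref{prop:split}, a decomposition of a pair of probability vectors whose weights turn out to be random-cluster edge probabilities. It needs no order on the spins, and it produces a coupling of whole configurations. We are not aware of an earlier proof that the Ising threshold suffices for Potts models in arbitrary fields, or for spin glasses in a field.

On the cubic lattice we obtain the following.

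\begin{thm}\label{thm:lattice}
Let $d\ge2$, and let $\beta_c$ be the critical inverse temperature of the Ising model on $\Z^d$. Consider a nearest-neighbour pair system on $\Z^d$, not necessarily translation invariant, whose interactions have strength at most $\beta$.
\begin{description}
\item{\bf (i)} If $\beta\le\beta_c$, then the Gibbs measure is unique and all its single-site transforms are Gibbsian.
\item{\bf (ii)} If $\beta<\beta_c$, then strong spatial mixing holds, with constants $C,c>0$ that depend only on $d$ and $\beta$. That is, for all finite $A\subset\Lambda\subset\Z^d$, changing the boundary condition outside $\Lambda$ at one site $y$ changes the law of the spins in $A$ by at most $C\sum_{x\in A}e^{-c\|x-y\|_\infty}$ in total variation.
\item{\bf (iii)} If $b^{d-1}\beta\le\beta_c$, then every transform of the Gibbs measure on blocks of side $b$ is Gibbsian. If $b^{d-1}\beta>\beta_c$, then for each $q\ge2$ some transformation on such blocks makes every Gibbs measure of the $q$-state Potts model at inverse temperature $\beta$ non-Gibbsian.
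\end{description}
\end{thm}

For this class of systems Dobrushin's condition reads $2d\tanh\beta<1$, which has the best possible constant in the mean-field limit (see Simon \cite{S}). On $\Z^2$ it stops at $\beta\approx0.255$, while $\beta_c\approx0.441$. Part (iii) makes sharp van Enter's observation \cite{vE} that block transformations can be ill defined at arbitrarily high temperatures.

Section \ref{sect:model} introduces the models, and Section \ref{sect:quasilocal} expresses Gibbsianness of a transform in terms of the hidden spins. Theorem \ref{thm:coupling} is proved in Section \ref{sect:coupling}, which does not depend on Section \ref{sect:quasilocal}. Theorems \ref{thm:gibbs} and \ref{thm:lattice} are proved in Section \ref{sect:gibbs}.

\section{The models}\label{sect:model}

\subsection{Pair systems in finite volume}

A {\bf pair system} on a graph $G=(V,E)$ consists of a finite set $S_x$ and a weight $\nu_x:S_x\to[0,\infty)$, not identically zero, for each vertex $x$, and an interaction $\Phi_{xy}:S_x\times S_y\to\R$ for each edge $\langle x,y\rangle$. We put $\Phi_{yx}(b,a)=\Phi_{xy}(a,b)$, and we set $\Phi_{xy}=0$ and $J_{xy}=0$ when $x$ and $y$ are not adjacent.

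If $G$ is finite, the Gibbs measure in the field $f=(f_x:S_x\to\R)_{x\in V}$ is
\[
\pi^f(\xi)=\frac1Z\prod_{x\in V}\nu_x(\xi(x))\,
\exp\Big(\sum_{\langle x,y\rangle\in E}\Phi_{xy}(\xi(x),\xi(y))+\sum_{x\in V}f_x(\xi(x))\Big).
\]
The weights $\nu_x$ may contain any external field and any restriction of the spin values. We keep $f$ apart because it is the part that will be varied. By (\ref{eq:strength}), the system is bounded by $J$ if and only if
\begin{equation}\label{eq:bounded}
\osc\big(\Phi_{xy}(\cdot,b)-\Phi_{xy}(\cdot,b')\big)\le4J_{xy}
\qquad\mbox{for all }x,y\mbox{ and all }b,b'\in S_y .
\end{equation}

The $q$-state {\bf Potts model} with couplings $J$ has $S_x=\{1,\dots,q\}$, $\nu_x\equiv1$ and $\Phi_{xy}(a,b)=2J_{xy}I_{\{a=b\}}$. The {\bf Ising model} has $S_x=\{-1,1\}$, $\nu_x\equiv1$ and $\Phi_{xy}(a,b)=J_{xy}ab$. Both are bounded by $J$. We write $\langle\cdot\rangle_{G,h}$ for Ising expectations in the field $f_x(a)=h_xa$, and $\sigma_x$ for the Ising spin at $x$.

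\subsection{The random-cluster model}

Let $G$ be finite and $h\in[0,\infty)^V$. Add a {\bf ghost} vertex $\gh$, joined to each $x\in V$ by an edge with coupling $J_{x\gh}=h_x$. The measure $\varphi_{G,h}$ gives a set $\omega$ of (open) edges of the enlarged graph a probability proportional to
\[
2^{k(\omega)}\prod_{e\in\omega}(e^{2J_e}-1),
\]
where $k(\omega)$ counts the connected components of $(V\cup\{\gh\},\omega)$. Let $\CC$ be the set of $x\in V$ that are connected to $\gh$. The Edwards--Sokal coupling (see \cite{GHM}) gives
\begin{equation}\label{eq:ES}
\varphi_{G,h}(x\in\CC)=\langle\sigma_x\rangle_{G,h}.
\end{equation}

\subsection{Pair systems in infinite volume}

Let $G$ be countably infinite and locally finite. In this case we discard spin values of weight zero, so that $\nu_x>0$. For finite $\Lambda\subset V$, let $\partial\Lambda$ be the set of vertices outside $\Lambda$ with a neighbour in $\Lambda$. For a configuration $\zeta$ outside $\Lambda$, let $\pi_\Lambda^\zeta$ be the Gibbs measure on the subgraph induced by $\Lambda$, in the field
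\[
f_x=\sum_{y\notin\Lambda}\Phi_{xy}(\cdot,\zeta(y)).
\]
A {\bf Gibbs measure} is a probability measure on $\prod_xS_x$ that has the $\pi_\Lambda^\zeta$ as conditional distributions. At least one exists, by compactness. By (\ref{eq:bounded}), the fields of two boundary conditions $\zeta$ and $\zeta'$ satisfy (\ref{eq:fields}) with
\begin{equation}\label{eq:bc}
h_x=\sum_{y\notin\Lambda:\ \zeta(y)\ne\zeta'(y)}J_{xy},
\qquad\mbox{and hence also with}\qquad
h^\Lambda_x=\sum_{y\notin\Lambda}J_{xy}.
\end{equation}

Let $m_\Lambda(x)=\langle\sigma_x\rangle_{\Lambda,h^\Lambda}$ be the Ising magnetization with plus boundary condition. It is classical (see \cite{GHM}) that $m_\Lambda(x)$ decreases to a limit $m(x)\ge0$ as $\Lambda\uparrow V$, and that the Ising model has a unique Gibbs measure if and only if $m(x)=0$ for all $x$.

\subsection{Transformed measures}

A {\bf single-site transformation} is a family of stochastic matrices $K_x(a,k)$, where $a\in S_x$ and $k$ runs over a finite set $T_x$. We assume that every $k\in T_x$ has $K_x(a,k)>0$ for some $a$. Draw $X$ from a Gibbs measure $\pi$, and given $X$ draw the $Y(x)$ independently from $K_x(X(x),\cdot)$. The law $\mu$ of $Y$ is the {\bf transform} of $\pi$. Fuzzy Potts measures, decimated measures, and measures evolved under independent spin flips are all of this form.

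A transformation {\bf on blocks of side $b$} is defined in the same way, after partitioning $\Z^d$ into the cubes $bz+\{1,\dots,b\}^d$, $z\in\Z^d$, and regarding the configuration in each cube as one spin.

\section{Gibbsianness and quasilocality}\label{sect:quasilocal}

We take the usual characterization of Gibbs measures \cite[Thm.\ 2.12]{vEFS} as our definition.

\begin{defn}
The law $\mu$ of $Y$ is {\bf Gibbsian} if its conditional probabilities $\mu(Y(W)=\xi\,|\,Y(V\setminus W)=\eta)$, for finite $W$, have versions $\gamma_W(\xi\,|\,\eta)$ with two properties. They are {\bf uniformly nonnull}: $\inf_\eta\gamma_{\{x\}}(k\,|\,\eta)>0$ for all $x$ and $k$. And they are {\bf quasilocal}: for all $W$ and $\xi$,
\begin{equation}\label{eq:ql}
\lim_{\Lambda\uparrow V}\ \sup_{\eta=\eta'\ {\rm on}\ \Lambda\setminus W}
\big|\gamma_W(\xi\,|\,\eta)-\gamma_W(\xi\,|\,\eta')\big|=0 .
\end{equation}
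\end{defn}

Let $W\subset\Lambda$ be finite. Define $\pi_\Lambda^{\zeta,\eta}$ like $\pi_\Lambda^\zeta$, but with $\nu_x(a)$ replaced by $\nu_x(a)K_x(a,\eta(x))$ for $x\in\Lambda\setminus W$. Only the weights have changed, so a bound $J$ on the original system is also a bound on the new one. Put
\[
\gamma_{W,\Lambda}(\xi\,|\,\eta,\zeta)=\pi_\Lambda^{\zeta,\eta}\Big(\prod_{x\in W}K_x(X(x),\xi(x))\Big),
\]
and let $I_{W,\Lambda}(\xi\,|\,\eta)$ be the smallest closed interval containing these numbers as $\zeta$ varies. This interval depends on $\eta$ only through $\eta(\Lambda\setminus W)$.

\begin{lem}\label{lem:intervals}
The intervals $I_{W,\Lambda}(\xi\,|\,\eta)$ decrease as $\Lambda$ grows. For any Gibbs measure $\pi$ we have, almost surely,
\begin{equation}\label{eq:bayes}
\P\big(Y(W)=\xi\,\big|\,Y(V\setminus W),X(V\setminus\Lambda)\big)=\gamma_{W,\Lambda}(\xi\,|\,Y,X)
\end{equation}
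and $\P(Y(W)=\xi\,|\,Y(V\setminus W))\in I_{W,\Lambda}(\xi\,|\,Y)$.
\end{lem}

\noindent{\bf Proof:}
Let $\Lambda\subset\Lambda'$. Conditioning $\pi_{\Lambda'}^{\zeta,\eta}$ on the spins in $\Lambda'\setminus\Lambda$ shows that $\gamma_{W,\Lambda'}(\xi\,|\,\eta,\zeta)$ is an average of values of $\gamma_{W,\Lambda}(\xi\,|\,\eta,\cdot)$. This is the first claim. Given $X$ and $Y$ outside $\Lambda$, the law of $X(\Lambda)$ is $\pi_\Lambda^X$, and (\ref{eq:bayes}) follows by Bayes' rule. Averaging (\ref{eq:bayes}) over $X(V\setminus\Lambda)$ gives the last claim. $\Cox$

\medskip\noindent
The interval $I_{\{x\},\{x\}}(k\,|\,\eta)$ does not depend on $\eta$, and its endpoints are positive. So there are constants $c_x>0$ with
\begin{equation}\label{eq:nonnull}
I_{\{x\},\Lambda}(k\,|\,\eta)\subset[c_x,1]\qquad\mbox{for all }\Lambda\ni x,\ k\mbox{ and }\eta,
\end{equation}
and only quasilocality is at issue.

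\section{Comparison with the Ising model}\label{sect:coupling}

\subsection{Two decompositions}

For $\lambda,h\ge0$, put
\[
w(\lambda,h)=\frac{1-e^{-2h}}{1+e^{-2(\lambda+h)}} .
\]
The proof of Theorem \ref{thm:coupling} works because this number appears in two different decompositions.

The first concerns a single spin. Let $\PP$ be the set of probability vectors on a finite set $S$. For strictly positive $P\in\PP$ and $g:S\to[0,\infty)$ not identically zero, write $P(g)=\sum_aP(a)g(a)$, and let $P_g=gP/P(g)$ be the {\bf tilt} of $P$ by $g$. Let $\TT(P,Q)\subset\PP^2$ be the convex hull of the pairs $(P_g,Q_g)$, where the same $g$ is used in both coordinates.

\begin{prop}\label{prop:split}
Let $P,Q,P',Q'\in\PP$ be strictly positive, and suppose that
\[
\osc\log\frac PQ\le4\lambda
\qquad\mbox{and}\qquad
\osc\Big(\log\frac{P'}{Q'}-\log\frac PQ\Big)\le4h .
\]
Then, with $w=w(\lambda,h)$,
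\[
(P',Q')\in(1-w)\,\TT(P,Q)+w\,\PP^2 .
\]
\end{prop}

In words: a field that acts differently on two systems can be traded for a random field that acts on both in the same way, except with probability $w$.

The second decomposition reveals one edge of the random-cluster model. For $v\in V$, let $h^0$ be $h$ with $h_v$ replaced by $0$. Let $G-v$ be $G$ with $v$ deleted, and put $h^1_x=h_x+J_{xv}$ for $x\ne v$.

\begin{prop}\label{prop:rc}
Define $\lambda\in[0,\infty)$ by $\tanh\lambda=\varphi_{G,h^0}(v\in\CC)$, and let $w=w(\lambda,h_v)$. Then
\[
\varphi_{G,h}(\CC\in\cdot)=(1-w)\,\varphi_{G,h^0}(\CC\in\cdot)+w\,\varphi_{G-v,h^1}(\CC\cup\{v\}\in\cdot).
\]
\end{prop}

We also need a standard fact about Hilbert's projective metric (compare \cite{Bi}). Here $\|P-Q\|=\max_A|P(A)-Q(A)|$ is the total variation distance.

\begin{lem}\label{lem:hilbert}
Let $P,Q\in\PP$ be strictly positive. If $\|P_g-Q_g\|\le\tanh\lambda$ for all $g$, then $\osc\log(P/Q)\le4\lambda$.
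\end{lem}

\noindent{\bf Proof:}
For $a\ne b$, define $\ell$ by $e^{4\ell}=P(a)Q(b)/(P(b)Q(a))$. Take $g=(PQ)^{-1/2}$ on $\{a,b\}$ and $g=0$ elsewhere. Then $P_g(a)/P_g(b)=e^{2\ell}$ and $Q_g(a)/Q_g(b)=e^{-2\ell}$, so $\|P_g-Q_g\|=|\tanh\ell|$. Hence $|\ell|\le\lambda$. $\Cox$

\subsection{Proofs}

{\bf Proof of Theorem \ref{thm:coupling} from Propositions \ref{prop:split} and \ref{prop:rc}:}
We use induction on $|V|$ and, for fixed $|V|$, on the number of vertices with $h_x>0$. The statement is proved for all pair systems at once, and in particular for all choices of the weights $\nu_x$.

If no vertex has $h_x>0$, then each $f_x-f'_x$ is constant, so $\pi^f=\pi^{f'}$. We take $X=X'$ and $\CC=\emptyset$.

Otherwise, fix $v$ with $h_v>0$, and let $\lambda$ and $w$ be as in Proposition \ref{prop:rc}. Let $S$ be the support of $\nu_v$. For $a\in S$, let $\rho_a$ and $\rho'_a$ be $\pi^f$ and $\pi^{f'}$ conditioned on spin $a$ at $v$. These conditional measures do not involve $\nu_v$, $f_v$ or $f'_v$. For a probability vector $R$ on $S$, write
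\[
\rho_R=\sum_aR(a)\rho_a,\qquad \rho'_R=\sum_aR(a)\rho'_a .
\]
Let $P$ and $Q$ be the laws of the spin at $v$ in the two systems after both $f_v$ and $f'_v$ have been replaced by $0$. They are strictly positive on $S$. Then
\[
\pi^f=\rho_{P'},\qquad \pi^{f'}=\rho'_{Q'},\qquad\mbox{where } P'\propto e^{f_v}P\ \mbox{ and }\ Q'\propto e^{f'_v}Q .
\]
The induction hypothesis supplies two kinds of couplings.

\medskip\noindent
{\it Common tilts.} Replace $f_v$ and $f'_v$ by $0$, and $\nu_v$ by $g\nu_v$. The two Gibbs measures become $\rho_{P_g}$ and $\rho'_{Q_g}$, and (\ref{eq:fields}) holds with $h^0$ in place of $h$. So these measures can be coupled to agree outside a set with law $\varphi_{G,h^0}(\CC\in\cdot)$.

\medskip\noindent
{\it Fixed spins at $v$.} Let $a,a'\in S$. On $G-v$, the measures $\rho_a$ and $\rho'_{a'}$ are the Gibbs measures in the fields $f_x+\Phi_{xv}(\cdot,a)$ and $f'_x+\Phi_{xv}(\cdot,a')$. By (\ref{eq:bounded}), these fields satisfy (\ref{eq:fields}) with $h^1$ in place of $h$. So $\rho_a$ and $\rho'_{a'}$ can be coupled to agree outside a set with law $\varphi_{G-v,h^1}(\CC\cup\{v\}\in\cdot)$.

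\medskip\noindent
The couplings of the first kind show that $\|P_g-Q_g\|\le\varphi_{G,h^0}(v\in\CC)=\tanh\lambda$ for every $g$. By Lemma \ref{lem:hilbert}, $\osc\log(P/Q)\le4\lambda$. Moreover, $\log(P'/Q')-\log(P/Q)$ differs from $f_v-f'_v$ by a constant, so its oscillation is at most $4h_v$. Proposition \ref{prop:split} therefore gives functions $g_j$, a probability vector $(\alpha_j)$, and $R,R'\in\PP$ such that
\[
(P',Q')=(1-w)\sum_j\alpha_j\,(P_{g_j},Q_{g_j})+w\,(R,R').
\]
The maps $R\mapsto\rho_R$ and $R\mapsto\rho'_R$ are linear, so
\[
(\pi^f,\pi^{f'})=(1-w)\sum_j\alpha_j\,(\rho_{P_{g_j}},\rho'_{Q_{g_j}})
+w\sum_{a,a'}R(a)R'(a')\,(\rho_a,\rho'_{a'}).
\]
Choose one of the pairs on the right, with probability equal to its coefficient, and use the coupling found above for that pair. The resulting triple satisfies (a) and (c). It satisfies (b) by Proposition \ref{prop:rc}. $\Cox$

\medskip\noindent
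{\bf Proof of Proposition \ref{prop:split}:}
Write $\TT=\TT(P,Q)$, and $\KK_u=(1-u)\TT+u\PP^2$ for $u\in[0,1]$. Each $\KK_u$ is convex. Since $\TT\subset\PP^2$ and $\PP^2$ is convex, $\KK_u$ increases with $u$. Tilting by the indicator of a point shows that $(\delta_a,\delta_a)\in\TT$, so $(R,R)\in\TT$ for every $R\in\PP$. We must show that $(P',Q')\in\KK_w$, and we may assume that $P'\ne Q'$.

We first reduce to two spin values. Let $D=P'-Q'$ and $M=\sum_a\max(D(a),0)>0$. Consider the functions
\[
g_{ab}=\frac{|D(b)|}{M}\,I_{\{a\}}+\frac{D(a)}{M}\,I_{\{b\}}\qquad\mbox{for } D(a)>0>D(b),
\]
together with the indicators $I_{\{c\}}$ of the points with $D(c)=0$. These functions sum to $1$, and each of them satisfies $P'(g)=Q'(g)$. Hence
\[
(P',Q')=\sum_gP'(g)\,(P'_g,Q'_g)
\]
is a convex combination. The terms with $g=I_{\{c\}}$ lie in $\TT$. So it suffices to show that $(P'_g,Q'_g)\in\KK_w$ for $g=g_{ab}$.

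From now on all vectors are supported on $\{a,b\}$, with coordinates listed in this order. Call $U(a)U'(b)/(U(b)U'(a))$ the {\it cross-ratio} of a pair $(U,U')$ with positive coordinates. Write
\[
P'_g=(s,1-s),\qquad Q'_g=(1-t,t),
\]
where $s,t\in(0,1)$, and define $r$ and $\ell$ by
\[
e^{4r}=\frac{st}{(1-s)(1-t)}=\frac{P'(a)Q'(b)}{P'(b)Q'(a)},
\qquad
e^{4\ell}=\frac{P(a)Q(b)}{P(b)Q(a)} .
\]
Since $D(a)>0>D(b)$, we have $r>0$, or equivalently $s>1-t$. The hypotheses give $\ell\le\lambda$ and $r\le\ell+h$.

Any pair $(U,U')$ with cross-ratio $e^{4\ell}$ lies in $\TT$, because it is the tilt of $(P,Q)$ by $U/P$. Any pair with cross-ratio $1$ lies in $\TT$, because then $U=U'$.

\medskip\noindent
{\it Case 1: $r\le\ell$.} Remove mass $u\in[0,1-t)$ from the point $a$ in both vectors, and renormalize. The new pair has cross-ratio
\[
\frac{(s-u)\,t}{(1-s)(1-t-u)} .
\]
This equals $e^{4r}$ at $u=0$ and tends to infinity as $u\uparrow1-t$, so it equals $e^{4\ell}$ for some $u$. Thus $(P'_g,Q'_g)$ is a convex combination of an element of $\TT$ and $(\delta_a,\delta_a)$. It therefore lies in $\TT\subset\KK_w$.

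\medskip\noindent
{\it Case 2: $r>\ell$.} Put $\kappa=\max(\ell,0)$, so that $0<r-\kappa\le h$. For $0\le u<\min(s,t)$ we can write
\[
(P'_g,Q'_g)=(1-u)\,(U,U')+u\,(\delta_a,\delta_b),
\qquad
U=\frac{(s-u,\,1-s)}{1-u},\quad U'=\frac{(1-t,\,t-u)}{1-u}.
\]
The cross-ratio of $(U,U')$ is $e^{4r}(1-u/s)(1-u/t)$. It decreases continuously from $e^{4r}$ to $0$, so we may choose $u$ to make it $e^{4\kappa}$. Then $(U,U')\in\TT$, and $(P'_g,Q'_g)\in\KK_u$.

It remains to check that $u\le w$. By the inequality between arithmetic and geometric means,
\[
\frac12\Big(\frac1s+\frac1t\Big)=1+\frac12\Big(\frac{1-s}{s}+\frac{1-t}{t}\Big)\ge1+e^{-2r}\ge1+e^{-2(\lambda+h)} .
\]
Using the same inequality once more, we get
\[
e^{-2h}\le e^{-2(r-\kappa)}=\sqrt{\Big(1-\frac us\Big)\Big(1-\frac ut\Big)}
\le1-\frac u2\Big(\frac1s+\frac1t\Big)\le1-u\,\big(1+e^{-2(\lambda+h)}\big).
\]
This says that $u\le w(\lambda,h)$. $\Cox$

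\medskip\noindent
{\bf Proof of Proposition \ref{prop:rc}:}
Let $e$ be the edge between $v$ and $\gh$. Given that $e$ is closed, $\varphi_{G,h}$ becomes $\varphi_{G,h^0}$. Opening $e$ multiplies the weight of a configuration by $e^{2h_v}-1$ if $v$ was already connected to $\gh$, and by half of this otherwise. The odds that $e$ is open are therefore
\[
(e^{2h_v}-1)\,\frac{1+\tanh\lambda}{2}=\frac{e^{2h_v}-1}{1+e^{-2\lambda}}=\frac{w}{1-w},
\]
so $e$ is open with probability $w$.

Given that $e$ is open, we may identify $v$ with $\gh$. The edges from a vertex $x$ to $v$ and to $\gh$ then become parallel. The configurations of these two edges in which at least one is open have total weight $e^{2J_{xv}}e^{2h_x}-1$. So the two act as a single edge with coupling $h^1_x$, and $\CC\setminus\{v\}$ has the law of $\CC$ under $\varphi_{G-v,h^1}$. $\Cox$

\subsection{Correlation inequalities}

Let $\pi^f_A$ denote the marginal of $\pi^f$ on $A\subset V$.

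\begin{cor}\label{cor:ineq}
In the setting of Theorem \ref{thm:coupling}, let $A\subset V$ be nonempty.
\begin{description}
\item{\bf (i)} We have
\[
\|\pi^f_A-\pi^{f'}_A\|\le\varphi_{G,h}(\CC\cap A\ne\emptyset)\le\sum_{x\in A}\langle\sigma_x\rangle_{G,h}.
\]
\item{\bf (ii)} Let $\theta$ be the mean of the spin in $A$ under $\langle\cdot\rangle_{G,h}$, conditioned on all spins in $A$ being equal. Then for every configuration $\xi$ on $A$,
\[
\pi^f_A(\xi)\le\Big(\frac{1+\theta}{1-\theta}\Big)^2\pi^{f'}_A(\xi).
\]
\item{\bf (iii)} For $x\ne y$ and functions $F:S_x\to[-1,1]$ and $F':S_y\to[-1,1]$,
\[
\big|{\rm Cov}_{\pi^f}\big(F(X(x)),F'(X(y))\big)\big|\le\langle\sigma_x\sigma_y\rangle_{G,0}.
\]
\end{description}
\end{cor}

\noindent{\bf Proof:}
Part (i) follows from the coupling and (\ref{eq:ES}).

For (ii), regard the configuration on $A$ as one spin, and absorb the interactions inside $A$ into its weight. Strength and oscillation are subadditive. So the hypotheses of Theorem \ref{thm:coupling} hold on the contracted graph, with coupling $\sum_{x\in A}J_{xy}$ between $A$ and $y$, and with $h_A=\sum_{x\in A}h_x$. The Ising magnetization at the contracted vertex is $\theta$. Apply (i) with all possible weights at this vertex, and then Lemma \ref{lem:hilbert}. This bounds the oscillation of $\log(\pi^f_A/\pi^{f'}_A)$, on the common support, by $2\log\frac{1+\theta}{1-\theta}$. The minimum of this function is at most $0$, and (ii) follows.

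For (iii), condition on two different values at $y$, and apply (i) on $G-y$ with $h_z=J_{zy}$. Since $\langle\sigma_x\rangle_{G-y,h}=\langle\sigma_x\sigma_y\rangle_{G,0}$, the conditional mean of $F(X(x))$ given $X(y)$ has oscillation at most $2\langle\sigma_x\sigma_y\rangle_{G,0}$. Finally, the covariance of two random variables is at most a quarter of the product of their oscillations. $\Cox$

\medskip\noindent
{\bf Remark:} Theorem \ref{thm:coupling} extends to compact metric spin spaces, with probability measures $\nu_x$ and continuous interactions and fields. Approximate each $\nu_x$ weakly by finitely supported measures, and take a subsequential limit of the triples. Properties (a) and (b) pass to the limit, and so does (c), which defines a closed set. This covers, for instance, rotor and Heisenberg models in arbitrary fields.

\section{Gibbs properties on infinite graphs}\label{sect:gibbs}

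\subsection{Proofs}

Theorem \ref{thm:gibbs} follows from two propositions, one for each regime of the Ising model.

\begin{prop}\label{prop:good}
Suppose that $m(x)=0$ for all $x$. Then every pair system bounded by $J$ has a unique Gibbs measure, and every single-site transform of it is Gibbsian. Moreover, if $W\subset\Lambda$ are finite and $\eta=\eta'$ on $\Lambda\setminus W$, then
\begin{equation}\label{eq:modulus}
\big|\gamma_W(\xi\,|\,\eta)-\gamma_W(\xi\,|\,\eta')\big|\le\sum_{x\in W}m_\Lambda(x).
\end{equation}
\end{prop}

Say that a pair system {\bf contains the Ising model} with couplings $J$ if there are distinct values $a_x^+,a_x^-\in S_x$ and constants $c_{xy}$ such that
\[
\nu_x(a_x^+)=\nu_x(a_x^-)\qquad\mbox{and}\qquad\Phi_{xy}(a_x^s,a_y^t)=J_{xy}st+c_{xy}\quad\mbox{for } s,t=\pm1 .
\]
The Potts model does so, with $a_x^+=1$ and $a_x^-=2$. For $\eps\in(0,1)$, the {\bf leaky fuzzy transformation} has $T_x=S_x\cup\{*\}$. It reports each of the values $a_x^\pm$ as $*$ with probability $1-\eps$, and correctly with probability $\eps$. All other values are reported correctly.

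\begin{prop}\label{prop:bad}
Suppose that $m(o)>0$ for some $o\in V$, and that a pair system contains the Ising model with couplings $J$. Then for every $\eps\in(0,1)$, the leaky fuzzy transform of each of its Gibbs measures is nonquasilocal.
\end{prop}

\noindent{\bf Proof of Theorem \ref{thm:gibbs} from Propositions \ref{prop:good} and \ref{prop:bad}:}
By Proposition \ref{prop:good}, (i) implies (ii) and (iii). The Ising and Potts models are bounded by $J$, so (ii) implies (i), and (iii) implies (iv). By Proposition \ref{prop:bad}, (iv) implies (i). $\Cox$

\medskip\noindent
{\bf Proof of Proposition \ref{prop:good}:}
By Corollary \ref{cor:ineq}(i) and (\ref{eq:bc}), the marginals of $\pi_\Lambda^\zeta$ and $\pi_\Lambda^{\zeta'}$ on $W$ are within $\sum_{x\in W}m_\Lambda(x)$ of each other in total variation. This tends to $0$ as $\Lambda\uparrow V$, so any two Gibbs measures agree on every finite set.

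The same bound applies to $\pi_\Lambda^{\zeta,\eta}$ and $\pi_\Lambda^{\zeta',\eta}$, for every $\eta$. So $I_{W,\Lambda}(\xi\,|\,\eta)$ has length at most $\sum_{x\in W}m_\Lambda(x)$. By Lemma \ref{lem:intervals}, these intervals shrink to a single point $\gamma_W(\xi\,|\,\eta)$, which is a version of the conditional probability. If $\eta=\eta'$ on $\Lambda\setminus W$, then $\gamma_W(\xi\,|\,\eta)$ and $\gamma_W(\xi\,|\,\eta')$ lie in the same interval. This gives (\ref{eq:modulus}), and hence quasilocality. Uniform nonnullness follows from (\ref{eq:nonnull}). $\Cox$

\medskip\noindent
{\bf Proof of Proposition \ref{prop:bad}:}
Take any version of the conditional probabilities at $o$, and write $p^\pm(\eta)=\gamma_{\{o\}}(a_o^\pm\,|\,\eta)$. For finite $\Lambda\ni o$ and $s=\pm1$, consider the event
\[
E_\Lambda^s=\big\{Y(x)=*\mbox{ for all }x\in\Lambda\setminus\{o\},\ \ Y(y)=a_y^s\mbox{ for all }y\in\partial\Lambda\big\}.
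\]
It has positive probability, since every finite pattern of hidden spins does.

On $E_\Lambda^s$ the hidden spins on $\partial\Lambda$ are known to be $a_y^s$. So by (\ref{eq:bayes}), almost surely on this event, $p^\pm(Y)=\gamma_{\{o\},\Lambda}(a_o^\pm\,|\,Y,a^s)$. In these two probabilities, the only hidden configurations that contribute take values in $\{a_x^+,a_x^-\}$ throughout $\Lambda$. Their weights are proportional to those of the Ising model in $\Lambda$ with boundary condition $s$. Therefore
\[
\frac{p^+(Y)-p^-(Y)}{p^+(Y)+p^-(Y)}=s\,m_\Lambda(o)\qquad\mbox{almost surely on }E_\Lambda^s .
\]
By (\ref{eq:nonnull}), the function $p^+-p^-$ is at least $2c_om(o)$ at some $\eta\in E_\Lambda^{+1}$, and at most $-2c_om(o)$ at some $\eta'\in E_\Lambda^{-1}$. These two configurations agree on $\Lambda\setminus\{o\}$. Since $\Lambda$ was arbitrary, (\ref{eq:ql}) fails. $\Cox$

\medskip\noindent
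For the lattice we use two known facts about the Ising model on $\Z^d$, $d\ge2$. First, $m\equiv0$ if and only if $\beta\le\beta_c$. The critical case is in \cite{Y} for $d=2$ and in \cite{ADS} for $d\ge3$. Second, for $\beta<\beta_c$ there are $C,c>0$ such that
\begin{equation}\label{eq:sharp}
m_{[-n,n]^d}(0)\le Ce^{-cn}\qquad\mbox{for all }n\ge0;
\end{equation}
see \cite{ABF,DT}.

\medskip\noindent
{\bf Proof of Theorem \ref{thm:lattice}:}
Part (i) follows from the first fact and Proposition \ref{prop:good}.

For (ii), use Corollary \ref{cor:ineq}(i) with $h_x=J_{xy}$, as (\ref{eq:bc}) allows. By Griffiths' inequalities, $\langle\sigma_x\rangle_{\Lambda,h}\le m_B(x)$, where $B$ is the cube with centre $x$ and radius $\|x-y\|_\infty-1$. Now apply (\ref{eq:sharp}).

For (iii), regard each block as one spin, and absorb the interactions inside it into its weight. Neighbouring blocks are joined by $b^{d-1}$ edges. So we obtain a nearest-neighbour pair system on $\Z^d$ with strength at most $b^{d-1}\beta$, and the first claim follows from (i). For the Potts model, let $a^+$ and $a^-$ be the block configurations that are constantly $1$ and constantly $2$. The block system then contains the Ising model with coupling $b^{d-1}\beta$, and Proposition \ref{prop:bad} gives the second claim. $\Cox$

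\subsection{Discussion}

On a tree $\Gamma$ with constant coupling $\beta$, Lyons \cite{L} showed that the Ising threshold is given by ${\rm br}(\Gamma)\tanh\beta=1$, where ${\rm br}(\Gamma)$ is the branching number. So this is the threshold in Theorem \ref{thm:gibbs} for every $q$. It also shows that the Gibbsianness of the fuzzy Potts model on trees can be unstable. Take the tree in which every vertex has degree three, and let
\[
3<e^{2\beta}<1+2\sqrt{q-1}.
\]
The $q$-state Potts model then has a unique Gibbs measure \cite{H96}, so its fuzzy version with spin partition $(2,1,\dots,1)$ is Gibbsian \cite{HK}. That measure corresponds to $\eps=0$ in Proposition \ref{prop:bad}, which shows that every leak $\eps\in(0,1)$ destroys the Gibbs property.

On $\Z^d$, the property in Theorem \ref{thm:lattice}(ii) is, for translation-invariant systems, one of the equivalent forms of complete analyticity \cite{DS}. It implies a logarithmic Sobolev inequality for the Glauber dynamics \cite{SZ}. These properties thus hold for all such systems of strength below $\beta_c$. For Ising spin glasses and random-field Potts models of strength at most $\beta<\beta_c$, Theorem \ref{thm:lattice}(ii) holds for every realization of the couplings and fields, with deterministic constants.

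Our comparison is exact for a class of interactions. A particular system in the class may of course have a unique Gibbs measure at lower temperatures, as the zero-field Potts model in the tree example does. We have not treated hard constraints between neighbouring spins, which have infinite strength, or interactions among three or more spins. For the latter, fixing one spin no longer acts on the others as a field, and we do not know whether an exact comparison exists.

\begin{thebibliography}{99}

\bibitem{ABF} M. Aizenman, D. J. Barsky and R. Fern\'andez, The phase transition in a general class of Ising-type models is sharp, {\it J. Stat. Phys.} {\bf 47} (1987), 343--374.

\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, {\it Comm. Math. Phys.} {\bf 334} (2015), 719--742.

\bibitem{BM} J. van den Berg and C. Maes, Disagreement percolation in the study of Markov fields, {\it Ann. Probab.} {\bf 22} (1994), 749--763.

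\bibitem{Bi} G. Birkhoff, Extensions of Jentzsch's theorem, {\it Trans. Amer. Math. Soc.} {\bf 85} (1957), 219--227.

\bibitem{DSS} J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, {\it Probab. Theory Related Fields} {\bf 186} (2023), 477--492.

\bibitem{D} R. L. Dobrushin, The description of a random field by means of conditional probabilities and conditions of its regularity, {\it Theory Probab. Appl.} {\bf 13} (1968), 197--224.

\bibitem{DS} R. L. Dobrushin and S. B. Shlosman, Completely analytical interactions: constructive description, {\it J. Stat. Phys.} {\bf 46} (1987), 983--1014.

\bibitem{DT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, {\it Comm. Math. Phys.} {\bf 343} (2016), 725--745.

\bibitem{vE} A. C. D. van Enter, Ill-defined block-spin transformations at arbitrarily high temperatures, {\it J. Stat. Phys.} {\bf 83} (1996), 761--765.

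\bibitem{vEFdHR} A. C. D. van Enter, R. Fern\'andez, F. den Hollander and F. Redig, Possible loss and recovery of Gibbsianness during the stochastic evolution of Gibbs measures, {\it Comm. Math. Phys.} {\bf 226} (2002), 101--130.

\bibitem{vEFS} A. C. D. van Enter, R. Fern\'andez and A. D. Sokal, Regularity properties and pathologies of position-space renormalization-group transformations: scope and limitations of Gibbsian theory, {\it J. Stat. Phys.} {\bf 72} (1993), 879--1167.

\bibitem{GHM} H.-O. Georgii, O. H\"aggstr\"om and C. Maes, The random geometry of equilibrium phases, in {\it Phase Transitions and Critical Phenomena}, Vol.\ 18, Academic Press, 2001, 1--142.

\bibitem{H96} O. H\"aggstr\"om, The random-cluster model on a homogeneous tree, {\it Probab. Theory Related Fields} {\bf 104} (1996), 231--253.

\bibitem{H3} O. H\"aggstr\"om, Is the fuzzy Potts model Gibbsian?, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 39} (2003), 891--917.

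\bibitem{HK} O. H\"aggstr\"om and C. K\"ulske, Gibbs properties of the fuzzy Potts model on trees and in mean field, {\it Markov Process. Related Fields} {\bf 10} (2004), 477--506.

\bibitem{HaK} K. Haller and T. Kennedy, Absence of renormalization group pathologies near the critical temperature. Two examples, {\it J. Stat. Phys.} {\bf 85} (1996), 607--637.

\bibitem{KO} C. K\"ulske and A. A. Opoku, The posterior metric and the goodness of Gibbsianness for transforms of Gibbs measures, {\it Electron. J. Probab.} {\bf 13} (2008), 1307--1344.

\bibitem{L} R. Lyons, The Ising model and percolation on trees and tree-like graphs, {\it Comm. Math. Phys.} {\bf 125} (1989), 337--353.

\bibitem{MVV} C. Maes and K. Vande Velde, The fuzzy Potts model, {\it J. Phys. A} {\bf 28} (1995), 4261--4270.

\bibitem{S} B. Simon, A remark on Dobrushin's uniqueness theorem, {\it Comm. Math. Phys.} {\bf 68} (1979), 183--185.

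\bibitem{SZ} D. W. Stroock and B. Zegarlinski, The logarithmic Sobolev inequality for discrete spin systems on a lattice, {\it Comm. Math. Phys.} {\bf 149} (1992), 175--193.

\bibitem{Y} C. N. Yang, The spontaneous magnetization of a two-dimensional Ising model, {\it Phys. Rev.} {\bf 85} (1952), 808--816.

\end{thebibliography}

\end{document}
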